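\documentclass[10pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\CC{\mathbb{C}}
\newcommand\DD{\mathbb{D}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\cH{\mathcal{H}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Ind}{Ind}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}

\title[Homology of the hyperelliptic locus in Torelli space]{Finite and Infinite Homology of the Hyperelliptic Locus in Torelli Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a component of the hyperelliptic locus in the Torelli space of genus $g$ curves of compact type. Kordek proved that its second rational homology has infinite dimension when $g\geq 3$. We decide, in every genus and every degree, whether the rational homology is zero, non-zero of finite dimension, or infinite-dimensional. In positive degree $k$ it is non-zero exactly when $2\leq k\leq g-1$. It is infinite-dimensional throughout this range with one exception: for $g\geq 5$ the third homology is finitely generated, even over $\ZZ$.
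\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma$ be a hyperelliptic involution of a closed oriented surface $S_g$ of genus $g\geq 2$. Its centralizer in the mapping class group is the \emph{hyperelliptic mapping class group} $\Delta_g$. The kernel of the action of $\Delta_g$ on $H_1(S_g,\ZZ)$ is the \emph{hyperelliptic Torelli group} $T\Delta_g$. The involution singles out a component $\cH_g[0]$ of the hyperelliptic locus in Torelli space, and this component is a $K(T\Delta_g,1)$. Its closure $\cH^c_g[0]$ in the Torelli space of curves of compact type is a complex manifold of dimension $2g-1$.

The problem of describing the topology of $\cH_g^c[0]$ goes back to Hain \cite{Hain}. Brendle--Margalit--Putman \cite[Theorem B]{BMP} proved his conjecture that it is simply-connected. Kordek \cite[Theorem 1.1]{Kordek} then showed that $H_2(\cH^c_g[0],\QQ)$ is infinite-dimensional for $g\geq3$. In genus $3$ he also showed that the homology vanishes above degree $3$, and he described $H_3$ as the kernel of a map to $H_2(T\Delta_3,\ZZ)$. The abelian cycles that span the image of this map have since been shown to be independent by Spiridonov \cite{Spiridonov}. Our main result treats all degrees and all genera.

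\begin{theorem}\label{main}
Let $g\geq 2$ and $k\geq 1$.
\begin{enumerate}
\item[(a)] If $2\leq k\leq g-1$, and either $k\neq 3$ or $g=4$, then $H_k(\cH^c_g[0],\QQ)$ is infinite-dimensional.
\item[(b)] If $g\geq 5$, then $H_3(\cH^c_g[0],\ZZ)$ is finitely generated, of rank at least $30\binom{2g+2}{6}$.
\item[(c)] If $k=1$ or $k\geq g$, then $H_k(\cH^c_g[0],\ZZ)=0$.
\end{enumerate}
\end{theorem}

Thus the natural guess, that Kordek's theorem holds in every degree from $2$ to $g-1$, fails in degree $3$ and nowhere else. The exception has a geometric source. Our infinite families of $k$-cycles meet the boundary components in non-trivial $(k-2)$-cycles. This is impossible for $k=3$, because the boundary components are simply-connected. We do not know whether the bound in (b) is sharp.

\begin{question}
What is the rank of $H_3(\cH_g^c[0],\ZZ)$ for $g\geq 5$?
\end{question}

The heart of Theorem \ref{main} is the intermediate range $3\le k\le g-2$. To reach it we need the auxiliary fact that $H_k(T\Delta_g,\ZZ)$ is finitely generated for $k\leq g-2$, and we include a proof (Theorem \ref{fg}). The case $k=1$ is due to Luo--Watanabe \cite{LW}, and the analogue for the full Torelli group is due to Gaifullin \cite{Gaifullin}. We follow Gaifullin's strategy of controlling the action of transvections and then applying bounded generation. Like Luo--Watanabe, we use the capping sequence of Brendle--Margalit \cite{BM}. The proof of (c) is a relative version of the argument by which Brendle--Childers--Margalit \cite{BCM} computed the cohomological dimension of $T\Delta_g$. The level four cover, from which we obtain non-zero classes, was used in degree one by Kordek--Margalit \cite{KM}.

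Section 2 collects the known results that we use. Section 3 contains three algebraic lemmas on transvections, which are applied to $T\Delta_g$ in Section 4. In Section 5 we construct non-zero classes from holomorphic forms. Parts (c) and (a) of Theorem \ref{main} are proved in Section 6, and part (b) in Section 7.

\section{Background}

As in \cite{Kordek}, $\Sp_g(\ZZ)$ is the group of integral symplectic $2g\times 2g$ matrices, and $[m]$ denotes a level $m$ subgroup. For a vector $x$ and $s\in\QQ$, we write $t_x^s$ for the transvection $z\mapsto z+s\langle z,x\rangle x$.

\subsection{The Boundary}\label{boundary}
Put $X_g=\cH_g^c[0]$, $X_g^\circ=\cH_g[0]$ and $\partial X_g=X_g-X_g^\circ$. Let $X_1=X_1^\circ$ be the upper half plane, and let $T\Delta_1=1$. The group
\[G=\Sp_g(\ZZ)[2]=\Delta_g[2]/T\Delta_g\]
acts on $X_g$, and $\Delta_g[2]/\langle\sigma\rangle=\pi_1(M_{0,2g+2})$; see \cite[Sections 2 and 3]{Kordek}.

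A simple closed curve on a marked sphere or disc is \emph{odd} or \emph{even} according to the parity of the number of marked points it encloses. The same words apply to the nodes of a stable marked rational curve. Dividing by the hyperelliptic involution maps $X_g$ onto the open subset of $\overline M_{0,2g+2}$ where all nodes are odd. Locally this map squares the smoothing parameter of each node.

It follows that $\partial X_g$ is a locally finite divisor with simple normal crossings. A \emph{stratum} of codimension $j$ is a connected component of an intersection of $j$ of its irreducible components. There are finitely many $G$-orbits of strata. Cutting at the nodes, and regluing at the labelled Weierstrass points, identifies a stratum $Z$ with a product
\[X_{g_0}\times\cdots\times X_{g_j},\qquad g_i\geq 1,\quad g_0+\dots+g_j=g.\]
We write $Z^\circ=\prod X_{g_i}^\circ$. The stratum determines an orthogonal splitting of $H_1(S_g,\ZZ)$, and it is preserved by the corresponding subgroup $\prod\Sp_{g_i}(\ZZ)[2]$. The orbit of each boundary component is infinite \cite[Proposition 4.4]{Kordek}.

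\subsection{Braid Groups}
Let $\DD$ be a disc with $n$ marked points, and let $P(\DD)$ be its pure braid group. Let $H(\DD)$ be the first rational homology of the double cover of $\DD$ branched at the marked points. An even curve $c$, always assumed to enclose at least two points, lifts to two curves with classes $\pm[c]$. The intersection form on $H(\DD)$ is non-degenerate for odd $n$, and has radical $\QQ[\partial\DD]$ for even $n$. For a subdisc $\DD'$ we have $H(\DD')\subset H(\DD)$.

Enlarge $\DD$, if necessary, to a disc with an odd number of marked points. Let $\beta(f)$ be the action of $f\in P(\DD)$ on the homology of the double cover of this disc, and put $K(\DD)=\ker\beta$. This is the kernel of the unreduced Burau representation at $-1$. Neither $K(\DD)$ nor the meaning of an equation $\beta(f)=t_x^s$ with $x\in H(\DD)$ depends on the enlargement. The Dehn twist about an even curve satisfies $\beta(T_c)=t_{[c]}^2$. We use the following facts.

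\smallskip
(B1) \emph{If $n$ is odd, every non-zero $x\in H(\DD)$ is a multiple of the class of an even curve. For all $n$ and all $x\in H(\DD)$, a positive power of $t_x$ lies in $\beta(P(\DD))$.}

For odd $n$, the image of $\beta$ is the level $2$ subgroup \cite{ACampo}. It acts transitively on the primitive vectors in each non-zero class mod $2$, and each such class contains an even curve. For even $n\geq 4$, it follows that $x$ lies in the span of the classes of two even curves that bound a pair of pants with $\partial\DD$. A power of $t_x$ is then the image of a multitwist about these three curves. The case $n=2$ is clear.

\smallskip
(B2) \emph{Let $n=2h+1$ or $2h+2$, with $h\geq2$. Capping the boundary of the double cover gives surjections $P(\DD)\to\Delta_h[2]$ and $K(\DD)\to T\Delta_h$, and the second one splits} \cite[Theorems 1.2 and 4.2]{BM}.

\smallskip
(B3) \emph{The group $K(\DD)$ is generated by squares of twists about curves enclosing $3$ or $5$ marked points} \cite[Theorem C and the paragraph following it]{BMP}.

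\smallskip
Fix a point of $\partial\DD$. Let $\mathcal A$ be the complex whose simplices are the isotopy classes of systems of arcs, with disjoint interiors, from this point to distinct marked points.

\smallskip
(B4) \emph{The complex $\mathcal A$ is $(n-2)$-connected, and the link of a simplex with $n-j$ vertices is $(j-2)$-connected} \cite[Proposition 7.2]{HW}.

\smallskip
The stabilizer of a simplex $\alpha$ is $P(\DD_\alpha)$, where $\DD_\alpha$ is the complementary subdisc. Intersection with the lift of an arc $a$ is a linear form $\ell_a$ on $H(\DD)$, defined up to sign. A maximal arc system exhibits the double cover as homotopy equivalent to a graph with two vertices and $n$ edges. Hence $H(\DD_\alpha)=\bigcap_{a\in\alpha}\ker\ell_a$, and this space has dimension $\max(j-1,0)$ when $\alpha$ has $n-j$ vertices.

\subsection{Arithmetic Groups}
Assume $g\geq2$. Tavgen \cite{Tavgen} proved that $\Sp_g(\ZZ)$ is a product of finitely many cyclic groups generated by root elements. We also need the following theorem.

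\begin{theorem}[Borel]\label{borel}
There are classes $x_{4i+2}\in H^{4i+2}(\Sp_g(\ZZ),\QQ)$ with the following property. For each finite-dimensional $\QQ[G]$-module $M$, the map
\[\QQ[x_2,x_6,\dots]\otimes M^G\to H^*(G,M)\]
is an isomorphism in degrees less than $g$.
\end{theorem}

For algebraic representations and arbitrary finite-index subgroups this is due to Borel \cite{Borel}; for the range see \cite{LS} and \cite[Theorem 4.6]{MPPRW}. The general case follows by transfer, since $M$ becomes algebraic on a subgroup of finite index \cite[\S16]{BMS}.

\section{Transvections}\label{transvections}

Let $\Lambda$ be a symplectic lattice and $V$ a subspace of $\Lambda\otimes\QQ$. Let $D\subset\Sp(\Lambda)$ be a subgroup containing a positive power of $t_x$ for every $x\in V$, and let $M$ be a $\ZZ[D]$-module.

For an isotropic subspace $L\subset V$, the rule $sx^2\mapsto t_x^s$ extends to an injective homomorphism $\exp:\Sym^2L\to\Sp(\Lambda\otimes\QQ)$. The intersection $U(L)$ of its image with $D$ is a lattice in that image. Hence $R(L)=\ZZ[U(L)]$ is a commutative Noetherian ring.

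Let $\mathfrak q$ be a prime of $R(L)$. Call $b\in \Sym^2L$ a \emph{relation} of $\mathfrak q$ if $\exp(sb)-1\in\mathfrak q$ for some integer $s\geq1$. The relations form a $\QQ$-subspace. Call $x\in L$ \emph{null} if $x^2$ is a relation. A \emph{prime of} $v\in M$ is a prime containing the annihilator of $v$.

For a subset $Y\subset L$, say that $v$ is \emph{$Y$-torsion} if it is killed by a product of elements $t_x^s-1$ with $x\in Y$, $s\geq1$ and $t_x^s\in D$. Equivalently, every prime of $v$ has a null vector in $Y$. This notion is unchanged if the vectors of $Y$ are rescaled. A module is $Y$-torsion if all its elements are. Minimal primes are associated. So if $v$ is not $Y$-torsion, some element of $R(L)v$ has as its annihilator a prime with no null vector in $Y$.

The next lemma is an elementary relative of the Bernstein inequality for quantum tori; compare \cite{MP}.

\begin{lemma}\label{key}
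Let $L\subset V$ be isotropic, let $Y\subset L$, and let $y,y'\in V\cap L^\perp$ satisfy $\langle y,y'\rangle\neq0$. Suppose that
\begin{enumerate}
\item $v$ is $\bigl(Y\cup(y'+L)\bigr)$-torsion, and
\item each prime of $v$ in $R(L+\QQ y)$ has a null vector in $Y$, or a relation $ly+b$ with $l\in Y$ and $b\in\Sym^2L$.
\end{enumerate}
Then $v$ is $Y$-torsion.
\end{lemma}

\begin{proof}
By (2), there are $u_i=\exp(s_i(l_iy+b_i))\in D$, with $l_i\in Y$, such that $\prod_i(u_i-1)v$ is $Y$-torsion. Suppose that $v$ is not $Y$-torsion. Take the last partial product that is not $Y$-torsion, and multiply it by suitable elements $t_x^s-1$ with $x\in Y$. This gives a vector $w$ that is not $Y$-torsion and is fixed by some $u_j$. The $u_i$ and the elements of $U(L)$ fix $L$ pointwise and preserve $y'+L$, so $w$ still satisfies (1).

Choose a minimal prime $\mathfrak q$ of $w$ in $R(L+\QQ y')$ with no null vector in $Y$. By (1), it has a null vector $z\in y'+L$. The element $u_j$ normalizes $U(L+\QQ y')$ and fixes $w$, so it permutes the finitely many minimal primes of $w$. Some power of $u_j$ therefore fixes $\mathfrak q$. Since $u_jz=z+al_j$ with $a\ne0$, the square $(z+sal_j)^2$ is a relation for infinitely many $s$. Hence $l_j\in Y$ is null, a contradiction.
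\end{proof}

Now fix a subspace $E\subset V\cap V^\perp$. A \emph{pair} $(L,L_0)$ consists of isotropic subspaces $E\subset L_0\subsetneq L\subset V$, and its codimension is $\dim L/L_0$. It is \emph{essential} if $M$ is not $(L-L_0)$-torsion. Define $\rk_EM$ to be the largest codimension of an essential pair, or $0$ if there is none. The definition is modelled on Howe's notion of rank \cite{Howe}.

A pair remains essential when the set $L-L_0$ is made smaller. Thus we may enlarge $L_0$, or pass to an essential pair $(L_1,E)$ of the same or smaller codimension. In particular, $\rk_EM=0$ if and only if $M$ is $(x+E)$-torsion for all $x\in V-E$. An upper bound on the rank is inherited by submodules, quotients, sums and extensions.

\begin{lemma}\label{rank}
\begin{enumerate}
\item[(a)] Suppose that the form on $V$ has rank $2h$ and that $\rk_EM=\rho>0$. Then there is an essential pair $(L,L_0)$ of codimension $\rho$ with $\dim L/E\geq h$.
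\item[(b)] Suppose that $V\cap V^\perp=E'=E\oplus\QQ e$, that $M$ is $(e+E)$-torsion, and that $\rk_{E'}M=0$. Then $\rk_EM\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take an essential pair of codimension $\rho$ with $\dim L$ maximal, and suppose that $\dim L/E<h$. Then there are $y,y'\in V\cap L^\perp$ with $\langle y,y'\rangle\ne0$. Choose $v$ whose annihilator in $R(L+\QQ y)$ is a prime $\mathfrak q$ with no null vector in $L-L_0$. The pair $(L+\QQ y',L_0)$ has codimension $\rho+1$, so it is not essential. By Lemma \ref{key}, $\mathfrak q$ has no relation $ly+b$ with $l\in L-L_0$ and $b\in\Sym^2L$.

If $y+l_1$ and $y+l_2$ are null, with $l_i\in L$, subtracting their squares now shows that $l_1-l_2\in L_0$. So all null vectors lie in $L_0+\QQ(y+l_1)$ for some $l_1\in L$. Then $(L+\QQ y,L_0+\QQ(y+l_1))$ is essential, contrary to maximality.

(b) Suppose that $(L_1,E)$ is essential, where $L_1=E\oplus\QQ x\oplus\QQ y$. Then $e\notin L_1$. Choose $v$ whose annihilator in $R(L_1+\QQ e)$ is a prime with no null vector in $L_1-E$. Since $\rk_{E'}M=0$, this prime has null vectors $y_1\in y+E'$ and $y_1+l$, with $l\in x+E'$. Thus $ly_1+\frac12l^2$ is a relation.

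Put $L=E'+\QQ x$, and choose $y'\in V\cap L^\perp$ with $\langle y_1,y'\rangle\neq0$. The vector $v$ is $(y'+E')$-torsion, so Lemma \ref{key} with $Y=\{l\}$ shows that $l$ is null. Hence every vector in the plane spanned by $l$ and $y_1$ is null. This plane meets $E$ trivially, and it meets the hyperplane $L_1$ of $L_1+\QQ e$ non-trivially. This is a contradiction.
\end{proof}

The last lemma is a variant of Gaifullin's argument \cite{Gaifullin}.

\begin{lemma}\label{bounded}
Let $g\geq 2$, and let $M$ be a finitely generated $\ZZ[G]$-module that is $\{x\}$-torsion for every $x\in\QQ^{2g}$. Then $M$ is a finitely generated abelian group.
\end{lemma}

\begin{proof}
After inducing, we may replace $G$ by $\Sp_g(\ZZ)$. Each root element lies in some $U(L)$, and finitely many powers of transvections generate a finite-index subgroup of $U(L)$. On $R(L)v$, each of these satisfies a monic polynomial with constant term $\pm1$. So $R(L)v$ is a finitely generated abelian group for every $v$. By Tavgen's theorem, the same is true of $\ZZ[\Sp_g(\ZZ)]v$.
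\end{proof}

\section{Homological Computations}

\subsection{Coefficient Systems}
Our induction replaces two marked points by a change of coefficients. We therefore need a class of coefficients that is stable under this operation.

A \emph{coefficient system} on $\DD$ consists of spaces $E\subset V\subset\Lambda\otimes\QQ$ as in Section \ref{transvections}, an isometry $V/E\cong H(\DD)$ written $x\mapsto\bar x$, a subgroup $\Gamma\subset P(\DD)\times\Sp(\Lambda)$, and a $\ZZ[\Gamma]$-module $W$. We require the following.
\begin{enumerate}
\item[(C1)] If $(f,A)\in\Gamma$, then $A$ preserves $V$ and $E$, and acts on $V/E$ as $f$ does.
\item[(C2)] $\Gamma\cap P(\DD)=K(\DD)$. For each $x\in V$ there is an element $(f,t_x^s)\in\Gamma$ with $s\geq1$ and $\beta(f)=t_{\bar x}^s$.
\item[(C3)] For each even curve $c$, possibly parallel to $\partial\DD$, every element of $W$ is killed by a product of elements $(T_c^s,t_x^{2s})-1$ of $\ZZ[\Gamma]$ with $s\geq 1$ and $\bar x=[c]$.
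\end{enumerate}

The group $D=\Gamma/K(\DD)\subset\Sp(\Lambda)$ acts on $H_k(K(\DD),W)$, so Section \ref{transvections} applies. By (B1), a coefficient system restricts to any subdisc $\DD'$. One replaces $V$ by the preimage of $H(\DD')$, and $\Gamma$ by the subgroup of all $(f,A)$ with $f\in P(\DD')$. We will often use the fact that an element centralizing a subgroup acts on the homology of that subgroup through its action on the coefficients.

\begin{proposition}\label{rankzero}
If $\DD$ has $n\geq2k+5$ marked points, then $\rk_EH_k(K(\DD),W)=0$ for every coefficient system on $\DD$.
\end{proposition}

We prove this by induction on $n$. Until the proof is complete, we fix $n\geq 2k+5$ and assume the proposition for all discs with fewer than $n$ marked points. Put $M=H_k(K(\DD),W)$. For a simplex $\alpha$ of $\mathcal A$, let $V_\alpha\subset V$ be the preimage of $H(\DD_\alpha)$. For an arc $a$, let $M_a$ be the image of $H_k(K(\DD_a),W)$ in $M$. The rank of $M_a$ is taken with respect to $V_a$.

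\subsection{Arcs in General Position}

\begin{lemma}\label{arcs}
Let $(L,L_0)$ be a pair of codimension $\rho\in\{1,2\}$, with $\dim L/E\geq k+2$ and $L_0\neq E$. If $\rk_EM_a<\rho$ for every arc $a$, then $(L,L_0)$ is not essential for $M$.
\end{lemma}

\begin{proof}
Let $r(\alpha)$ be the rank of the family of forms $\ell_a|_{L_0}$, $a\in\alpha$. Let $\mathcal B\subset\mathcal A$ be the subcomplex of those $\alpha$ for which none of these forms is zero and $|\alpha|-r(\alpha)<\rho$. We claim that $\mathcal B$ is $(k-1)$-acyclic.

Let $\alpha$ be a simplex of $\mathcal A$ with $n-j$ vertices. Then
\[r(\alpha)\geq\dim L_0/E-\max(j-1,0).\]
If $r(\alpha)>0$, then $\mathcal B\cap\alpha$ is either a simplex or the independence complex of a matroid of rank $r(\alpha)+\rho-1\geq k+1-j$. (For $\rho=2$ this is the elongation of the matroid of non-zero forms.) It is therefore $(k-1-j)$-acyclic. If $r(\alpha)=0$, then $j\geq\dim L_0/E+1\geq k+1$. In both cases, (B4) shows that the join of $\mathcal B\cap\alpha$ with the link of $\alpha$ is $(k-1)$-acyclic.

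The barycentric subdivision of $\mathcal A$ is obtained from that of $\mathcal B$ by adding the missing barycenters in order of decreasing dimension. Each step cones off one of these joins. So $H_i(\mathcal A,\mathcal B)=0$ for $i\leq k$, and the claim follows.

Consequently the equivariant homology $H_k^{K(\DD)}(\mathcal B,W)$ surjects onto $M$. It is computed by a spectral sequence with
\[\mathsf E^1_{p,q}=\bigoplus_{\alpha}H_q(K(\DD_\alpha),W),\]
where $\alpha$ runs over the orbits of $p$-simplices of $\mathcal B$. By (C1), the preimage of $U(L)$ in $\Gamma$ preserves $\mathcal B$, so $U(L)$ acts on the spectral sequence. If $x\in L\cap V_\alpha$, a power of $t_x$ preserves the summand of $\alpha$ and acts on it through the restricted coefficient system.

Let $p+q=k$ with $p\geq1$. Since $|\alpha|-r(\alpha)<\rho$, there is a vector $x\in L\cap V_\alpha$ outside $L_0$. Since $n-p-1\geq2q+5$, the summand of $\alpha$ is $(x+E)$-torsion by induction. For a vertex $a$ of $\mathcal B$, the pair $(L\cap V_a,L_0\cap V_a)$ has codimension $\rho$, so $M_a$ is $(L-L_0)$-torsion by hypothesis. Thus $M$ has a finite filtration whose quotients are $(L-L_0)$-torsion.
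\end{proof}

\subsection{Capping}
The critical case is $n=2k+5$ with $k\geq1$, which we assume in this subsection. Fix an arc $a$, put $\DD'=\DD_a$, and choose a subdisc $\DD''\subset\DD'$ with $2k+3$ marked points. Write $(V',\Gamma',D')$ and $(V'',\Gamma'',D'')$ for the restricted data. Let $e\in V'$ lift $[\partial\DD']$. Then $E'=E\oplus\QQ e$ is the radical of $V'=V''\oplus\QQ e$. Put $M'=H_k(K(\DD'),W)$.

\begin{lemma}\label{cap}
\begin{enumerate}
\item[(a)] The module $M'$ is $(e+E)$-torsion.
\item[(b)] The quotient of $M'$ by the $D'$-submodule generated by the image of $H_k(K(\DD''),W)$ has $\rk_{E'}=0$.
\item[(c)] Let $x\in V'-E'$ and $L=E+\QQ x$. Every prime in $R(L+\QQ e)$ of an element of $M'$ has a null vector in $x+E$, or a relation $le+b$ with $l\in x+E$ and $b\in\Sym^2L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from (C3), since $T_{\partial\DD'}$ is central in $P(\DD')$.

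Let $\pi$ be the kernel of $K(\DD')\to T\Delta_{k+1}$. Then $\Gamma'/\pi$ is the image of $\Gamma'$ in $\Delta_{k+1}[2]\times\Sp(\Lambda)$. Let $\Gamma^*$ be the preimage of $\Gamma'/\pi$ in $P(\DD'')\times\Sp(\Lambda)$. By (B2), the data $E'\subset V'$ and $\Gamma^*$ satisfy (C1) and (C2) on $\DD''$, and $\Gamma^*/K(\DD'')=D'$.

We claim that the $\Gamma^*$-modules $H_j(\pi,W)$ satisfy (C3). Let $c$ be an even curve in $\DD''$. The curves in $\DD'$ that become isotopic to $c$ when $\partial\DD'$ is capped are the vertices of a tree, whose edges are the disjoint pairs \cite[Section 7]{KLS}. The elements $(T_c^s,t_x^{2s})$ with $x\equiv[c]\bmod E'$ generate an abelian subgroup of $\Gamma'/\pi$. This subgroup acts on the spectral sequence for the action of $\pi$ on the tree.

For a vertex $c'$, the elements $(T_{c'}^s,t_x^{2s})\in\Gamma'$ with $\bar x=[c']$ map into this abelian group. They fix $c'$ and the adjacent edges, and they centralize the stabilizers of these cells in $\pi$. By (C3) for $W$, every element of the first page is killed by a product of the required form. This proves the claim.

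By induction, $H_i(K(\DD''),H_j(\pi,W))$ has $\rk_{E'}=0$ for $i\leq k-1$. By (B2), it surjects onto $H_i(T\Delta_{k+1},H_j(\pi,W))$. The Hochschild--Serre spectral sequence now gives
\begin{equation}\label{kernel}
\rk_{E'}\ker\bigl(M'\to H_k(T\Delta_{k+1},W_\pi)\bigr)=0.
\end{equation}

For (b), note that $K(\DD'')\subset\Gamma''\subset\Gamma^*$. The module $\Ind_{\Gamma''}^{\Gamma^*}W$ satisfies (C3), as one sees by conjugating the elements in (C3) for $W$. So does the kernel $W_1$ of its natural surjection onto $W_\pi$. In the exact sequence
\[\Ind_{D''}^{D'}H_k(K(\DD''),W)\to H_k(K(\DD''),W_\pi)\to H_{k-1}(K(\DD''),W_1),\]
the last term has $\rk_{E'}=0$ by induction. The middle term surjects onto $H_k(T\Delta_{k+1},W_\pi)$. Together with \eqref{kernel}, this proves (b).

For (c), use (B1) to rescale $x$ so that $x\equiv[c_1]\bmod E'$ for an even curve $c_1\subset\DD''$. Let $c_2$ be an even curve that bounds a pair of pants with $c_1$ and $\partial\DD'$. Then $[c_2]=[c_1]\pm\bar e$, and $T_{c_1}$ and $T_{c_2}$ have the same image in $\Delta_{k+1}$.

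By (C3), an element $w\in W_\pi$ is killed by products $\prod_i(\tau_i-1)$ and $\prod_j(\tau'_j-1)$ associated with $c_1$ and $c_2$. We may take the same exponent $s$ in all factors. The $\tau_i$ and $\tau_j'$ commute, and a prime containing both products contains some $\tau'_j\tau_i^{-1}-1$. Hence a power of $\prod_{i,j}(\tau_j'\tau_i^{-1}-1)$ kills $w$. In $\Gamma'/\pi$, each $\tau'_j\tau_i^{-1}$ has the form
\[\bigl(1,\exp(2s(x_2^2-x_1^2))\bigr),\qquad x_1\in x+E',\quad x_2\in x_1\pm e+E.\]
These elements centralize $T\Delta_{k+1}$. So products of the same kind kill every element of $H_k(T\Delta_{k+1},W_\pi)$.

By \eqref{kernel}, a prime of an element of $M'$ therefore has a relation $x_2^2-x_1^2$ as above, or a relation $z^2$ with $z\in x+E'$. If $z\in x+E$, we are done. In all other cases the relation is congruent modulo $\Sym^2L+Ee$ to $\lambda xe+\mu e^2$, with $\lambda\ne0$. By (a), there is also a relation congruent to $e^2$. A linear combination of the two has the form $le+b$ with $l\in x+E$.
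\end{proof}

\subsection{Finite Generation}

\begin{proof}[Proof of Proposition \ref{rankzero}]
If $n=5$ and $k=0$, the statement follows directly from (B1) and (C3). In the other cases, suppose that $\rho=\rk_EM>0$. By Lemma \ref{rank}(a), there is an essential pair $(L,L_0)$ of codimension $\rho$ with $\dim L/E\geq k+2$.

If $n\geq2k+6$, then every $M_a$ has rank $0$ by induction. Enlarging $L_0$ to a hyperplane of $L$ contradicts Lemma \ref{arcs}.

Now let $n=2k+5$ with $k\geq1$. It suffices to show that $\rk_EM_a<\min(\rho,2)$ for every arc $a$. Indeed, we may then enlarge $L_0$ to codimension $\min(\rho,2)$ and again contradict Lemma \ref{arcs}; here $L_0\neq E$ because $\dim L/E\geq 3$. Lemma \ref{cap}(c) and Lemma \ref{key}, applied with $y=e$, give the following statement.
\begin{enumerate}
\item[$(*)$] Let $E\subsetneq L_1\subset V'$ be isotropic, and let $y'\in V\cap L_1^\perp$ satisfy $\langle e,y'\rangle\neq0$. Then every $\bigl((L_1+\QQ y')-E\bigr)$-torsion element of $M_a$ is $(L_1-E)$-torsion.
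\end{enumerate}

We first show that $\rk_EM_a<\rho$. Let $(L_1,E)$ be essential for $M_a$. Then $e\notin L_1$ by Lemma \ref{cap}(a). Since $V/E$ is non-degenerate, there is a vector $y'$ as in $(*)$. So $(L_1+\QQ y',E)$ is essential for $M$, and $\dim L_1/E<\rho$.

Next we show that $\rk_EM_a\leq1$. Let $M''\subset M_a$ be the image of $H_k(K(\DD''),W)$. Two marked points lie outside $\DD''$, and $\DD'$ contains one of them. Choose a second disc that contains $\DD''$ and just the other one, and let $e'\in V$ lift its boundary class. The classes $\bar e$ and $\bar e'$ lie in the symplectic plane $H(\DD'')^\perp$ and are independent mod $2$, so $\langle e,e'\rangle\neq0$.

By Lemma \ref{cap}(a) for the second disc, every element of $M''$ is $(e'+E)$-torsion. By $(*)$ with $y'=e'$, it is then $(x+E)$-torsion for every $x\in V''-E$. Hence it is $(x+E')$-torsion for every $x\in V'-E'$, and so are its translates under $D'$. Lemma \ref{cap}(b) now gives $\rk_{E'}M_a=0$, and Lemma \ref{rank}(b) gives $\rk_EM_a\leq1$.
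\end{proof}

\begin{theorem}\label{fg}
For $k\leq g-2$, the group $H_k(T\Delta_g,\ZZ)$ is finitely generated, and it is $\{x\}$-torsion for every $x\in\QQ^{2g}$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{rankzero} with $n=2g+1$, $E=0$, $W=\ZZ$, and $\Gamma$ the graph of $\beta$. Together with (B2), this gives the second assertion.

For the first, we use induction on $k$. The groups $\Delta_g[2]$ and $G$ are of type $FP_\infty$. So $H_*(T\Delta_g,\ZZ)$ is the homology of a complex of finitely generated free $\ZZ[G]$-modules. Its homology below degree $k$ is finitely generated over $\ZZ$, hence of type $FP_\infty$ over $\ZZ[G]$. It follows, one degree at a time, that the modules of cycles up to degree $k$ are of type $FP_\infty$. Thus $H_k(T\Delta_g,\ZZ)$ is a finitely generated $\ZZ[G]$-module, and Lemma \ref{bounded} applies.
\end{proof}

\section{Holomorphic Forms at Level Four}

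\begin{lemma}\label{inject}
Let $\chi:G\to\{\pm1\}$ be a non-trivial character. For $k\leq g-1$, the restriction map $H^k(\Delta_g[2],\QQ_\chi)\to H^k(T\Delta_g,\QQ)$ is injective.
\end{lemma}

\begin{proof}
Let $B$ be the homotopy fiber of the map $BG\to\prod_{4i+2<g}K(\QQ,4i+2)$ given by the classes $x_{4i+2}$. Let $M$ be a finite-dimensional $\QQ[G]$-module, and consider the Serre spectral sequence of $B\to BG$ with coefficients in $M$. By Theorem \ref{borel}, in base degrees less than $g$ it agrees with that of the Koszul complex on these classes, tensored with $M^G$. Hence $H^p(B,M)=0$ for $1\leq p\leq g-2$. If $M^G=0$, this also holds for $p=g-1$.

Let $B'\to B\Delta_g[2]$ be the pullback of $B\to BG$. The classes $x_{4i+2}$ vanish on $\Delta_g$, since this group is rationally acyclic \cite{Kawazumi}. So the pullback has a section, and $H^k(\Delta_g[2],\QQ_\chi)$ injects into $H^k(B',\QQ_\chi)$.

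The spectral sequence of $B'\to B$ has
\[\mathsf E_2^{p,q}=H^p\bigl(B,H^q(T\Delta_g,\QQ)\otimes\QQ_\chi\bigr).\]
By Theorem \ref{fg} and the first paragraph, these groups vanish when $p+q=k$ and $p\geq1$. So $H^k(B',\QQ_\chi)$ injects into $H^k(T\Delta_g,\QQ)$.
\end{proof}

For $m\geq5$, let $\mathcal G$ be the graph on $\ZZ/m\ZZ$ with edges $\{i,i+1\}$ and $\{i,i+2\}$. Every vertex has valence $4$. Hence the expression
\[\omega=\prod_{\{i,j\}\in\mathcal G}(z_i-z_j)^{-1/2}\,\frac{dz_1\cdots dz_m}{\mathrm{vol}(\mathrm{PGL}_2)}\]
is invariant under M\"obius transformations. It defines, up to sign, a nowhere vanishing holomorphic form of top degree on $M_{0,m}$.

\begin{lemma}\label{L2}
The form $\omega$ is square-integrable.
\end{lemma}

\begin{proof}
Let $I$ be a set of vertices with $2\leq|I|\leq m-2$, spanning $\epsilon$ edges. Let $u$ be a local equation for the divisor of $\overline M_{0,m}$ where the points of $I$ collide. Along this divisor, $\omega$ has the order of $u^{|I|-1-\epsilon/2}\,du/u$. The number of edges leaving $I$ is $4|I|-2\epsilon$. So the exponent is positive exactly when more than four edges leave $I$.

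Suppose that $I$ consists of $r$ cyclic intervals. Then $2r$ edges $\{i,i+1\}$ leave $I$, which suffices if $r\geq3$. If $r=1$, four edges $\{i,i+2\}$ also leave $I$. If $r=2$, at least one does, since $I+2=I$ would force $m=4$. Thus all the exponents are positive. Since the boundary has normal crossings, the lemma follows.
\end{proof}

\begin{proposition}\label{nonzero}
For $2\leq k\leq g-1$, the map $H_k(X_g^\circ,\QQ)\to H_k(X_g,\QQ)$ is non-zero. For $k=3$ its rank is at least $30\binom{2g+2}{6}$.
\end{proposition}

\begin{proof}
Let $\mathcal Y^\circ\subset\mathcal Y$ be the quotients of $X_g^\circ\subset X_g$ by $\Sp_g(\ZZ)[4]$. They are smooth quasi-projective varieties. The deck group of $\mathcal Y^\circ\to M_{0,2g+2}$ is
\[G/\pm\Sp_g(\ZZ)[4]\cong(\ZZ/2\ZZ)^{g(2g+1)-1}.\]
Since $H_1(M_{0,2g+2},\ZZ)$ is free of rank $g(2g+1)-1$, this is the mod $2$ homology cover; compare \cite{BM4}.

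Choose $m=k+3$ of the $2g+2$ marked points and identify them with the vertices of $\mathcal G$. The forgetful map lifts to a dominant map from $\mathcal Y^\circ$ to the double cover of $M_{0,m}$ on which $\omega$ is single-valued. By Lemma \ref{L2}, $\omega$ extends holomorphically to a smooth projective model of this double cover. Its pullback is thus a non-zero holomorphic $k$-form on a smooth compactification of $\mathcal Y$. We obtain a class in $H^k(\mathcal Y,\CC)$ whose restriction to $\mathcal Y^\circ$ is non-zero \cite[3.2.13--3.2.14]{Deligne}.

The group $G$ acts on this class by a character $\chi$ with values $\pm1$. The value of $\chi$ on a loop around $z_i=z_j$ is $-1$ exactly when $\{i,j\}$ is an edge of $\mathcal G$. In particular $\chi\neq1$. By Lemma \ref{inject}, the pullback of the class to $X_g$ has non-zero restriction to $X_g^\circ$.

For $k=3$, the graph $\mathcal G$ is an octahedron, which can be placed on six given points in $15$ ways. This gives $15\binom{2g+2}{6}$ distinct characters. For each of them, the classes of $\omega$ and $\bar\omega$ are independent in $H^3(\mathcal Y^\circ,\CC)$, since they have different Hodge types. They remain independent on $X_g^\circ$ by Lemma \ref{inject}.
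\end{proof}

\section{The Combinatorics of the Boundary}

\subsection{Odd Multicurves}
Let $S$ be a sphere of \emph{type} $(h,r)$. This means that it has $2h+2$ marked points and $r$ punctures, where $h\geq-1$ and $2h+2+r\geq3$. Punctures are not counted when determining the parity of a curve. Let $O(S)$ be the augmented chain complex of the complex of essential odd curves on $S$, graded so that a multicurve with $j$ components has degree $j$. For a subgroup $F\subset\PMod(S)$, put
\[d(F,S)=\sup\{k: H_k(F,O(S)\otimes N)\neq0\text{ for some $F$-module }N\}.\]

These groups have a geometric meaning. Take the open subset of $\overline M_{0,2h+2+r}$ where all nodes are odd, and let $\widehat M(S)$ be its real oriented blow-up along the boundary divisors. Its universal cover is part of Harvey's bordification of Teichm\"uller space \cite{Harvey}. It is contractible, and its closed faces are contractible and indexed by odd multicurves. So $H_k(F,O(S)\otimes N)$ is the homology, relative to the boundary, of the cover of $\widehat M(S)$ with fundamental group $F$. For $S$ of type $(g,0)$ and $F=T\Delta_g$, this cover is the real oriented blow-up of $X_g$. Hence, for constant coefficients $N$,
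\begin{equation}\label{relative}
H_k(X_g,\partial X_g;N)\cong H_k(T\Delta_g,O(S)\otimes N).
\end{equation}

\begin{lemma}\label{fill}
Let $S'$ be obtained from $S$ by filling in a puncture, where $2h+2+r\geq4$, and let $F'$ be the image of $F$ in $\PMod(S')$. Suppose that $S'$ has a puncture, or that $F$ meets the point-pushing group in a subgroup of infinite index. Then $d(F,S)\leq d(F',S')+1$.
\end{lemma}

\begin{proof}
The map $\widehat M(S)\to\widehat M(S')$ is a fiber bundle. Its fiber is $S'$ with the marked points blown up to circles and the punctures removed. The boundary of the total space is the union of the fiberwise boundary and the preimage of the boundary of the base. Pass to the covers given by $F$ and $F'$. By hypothesis, the fiber becomes a connected non-compact surface. Its homology relative to its boundary vanishes above degree $1$, with any local coefficients. Now apply the relative Serre spectral sequence.
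\end{proof}

\begin{proposition}\label{dimension}
If $S$ has type $(g,0)$ with $g\geq1$, then $d(T\Delta_g,S)\leq g-1$.
\end{proposition}

\begin{proof}
We use induction on $g$, the case $g=1$ being trivial. Fix a primitive class $x\in H_1(S_g,\ZZ)$, and let $\mathcal{SB}_x$ be the complex of symmetric cycles of \cite[Section 2]{BCM}. Its vertices are the positive cycles $\sum k_i(c_i-\sigma c_i)$ representing $x$, supported on disjoint curves, with the $[c_i]$ linearly independent. Its cells are indexed by the multicurves that are unions of supports of vertices. Each cell thus determines a non-empty even multicurve $\mu$ on $S$. We use three facts from \cite[Theorem 2.1, Proposition 2.2 and Section 4.2]{BCM}.
\begin{itemize}
\item The complex $\mathcal{SB}_x$ is contractible.
\item The dimension of a cell is the number $z$ of components of $S-\mu$ without marked points.
\item The stabilizer $F_\mu\subset T\Delta_g$ of a cell contains no non-trivial multitwist about $\mu$.
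\end{itemize}
By the last fact, $F_\mu$ embeds in the product of its images $F_R\subset\PMod(R)$, where $R$ runs over the components of $S-\mu$.

An odd multicurve $\tau$ splits $H_1(S_g,\ZZ)$ orthogonally. Write $x=\sum x_i$ accordingly. The cells disjoint from $\tau$ form the product of the complexes $\mathcal{SB}_{x_i}$ of the capped pieces. Here a factor is a point if $x_i=0$, and it is unchanged when $x_i$ is rescaled. This product is contractible. Hence the double complex spanned by the pairs consisting of an odd multicurve and a cell disjoint from it is equivariantly quasi-isomorphic to $O(S)$.

Filter this double complex by the dimension of the cell. An orbit of cells contributes $H_{*-z}(F_\mu,\bigotimes_RO(R)\otimes N)$. By Shapiro's lemma and the Hochschild--Serre spectral sequence of a product, this vanishes above degree $z+\sum_Rd(F_R,R)$.

Let $R$ have type $(h,r)$, so that $r\geq1$ and $h<g$. We claim that
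\[d(F_R,R)\leq\begin{cases}h+r-1&\text{if }h\geq0,\\ h+r-2&\text{if }h=-1.\end{cases}\]
If $h\leq0$, apply Lemma \ref{fill} until only three marked points and punctures remain.

If $h\geq1$, apply it until one puncture remains, with preimages $p$ and $\sigma p$ in $S_h$. The two lifts of the corresponding curve of $\mu$ bound a connected subsurface of $S_g$ on the side away from $R$. So every class in $H_1(S_h,\{p,\sigma p\})$ comes from a closed cycle on $S_g$, and $F_\mu$ acts trivially on this relative group. Pushing $p$ along a homologically non-trivial loop of $S_h$, and $\sigma p$ along its image, acts on it with infinite order. Therefore Lemma \ref{fill} applies to the last puncture as well. The final image lies in $T\Delta_h$, and the claim follows by induction.

The dual graph of $\mu$ is a tree, so $\sum_R(r-2)=-2$. Also $\sum_R(h+1)=g+1$. Hence
\[z+\sum_Rd(F_R,R)\leq\sum_R(h+r-1)=g-1.\qedhere\]
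\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
The case $k=1$ is \cite[Theorem B]{BMP}. Let $Z$ be a stratum of codimension $j\geq0$. By \eqref{relative}, Proposition \ref{dimension} and the K\"unneth theorem, $H_k(Z,Z-Z^\circ;\ZZ)=0$ for $k>g-1-j$. Filtering $X_g$ by the number of nodes gives $H_k(X_g,\ZZ)=0$ for $k\geq g$.
\end{proof}

\subsection{Tubes Around Boundary Components}
Let $X_g'\subset X_g$ be the open set of curves with at most one node. The Thom isomorphism gives
\begin{equation}\label{thom}
H_k(X_g',X_g^\circ)\cong\bigoplus_ZH_{k-2}(Z^\circ),
\end{equation}
where $Z$ runs over the boundary components.

\begin{proof}[Proof of Theorem \ref{main}(a)]
We use rational coefficients. Suppose first that $k\neq3$. Choose infinitely many distinct boundary components $Z_i\cong X_{g-1}\times X_1$. There are classes $a_i\in H_{k-2}(Z_i^\circ)$ with non-zero image in $H_{k-2}(Z_i)$. For $k=2$ take the class of a point, and for $k\geq4$ use Proposition \ref{nonzero} in genus $g-1$.

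By \eqref{thom}, the $a_i$ span an infinite-dimensional subspace of $H_k(X_g',X_g^\circ)$. Since $k-1\leq g-2$, the space $H_{k-1}(X_g^\circ)$ is finite-dimensional by Theorem \ref{fg}. So an infinite-dimensional space of combinations $\sum\lambda_ia_i$ lifts to $H_k(X'_g)$. Map such a lift to $H_k(X_g)$ and apply the Gysin map $H_k(X_g)\to H_{k-2}(Z_i)$. The result is the image of $\lambda_ia_i$. The class in $H_k(X_g)$ therefore determines all the $\lambda_i$, and $H_k(X_g)$ is infinite-dimensional.

Now let $k=3$ and $g=4$. The space $M=H_3(X_4)$ is non-zero by Proposition \ref{nonzero}, and the higher homology of $X_4$ vanishes by part (c). Suppose that $M$ is finite-dimensional. Let $U$ be the intersection of $\Sp_4(\ZZ)[4]$ with a maximal unipotent $\QQ$-subgroup. It acts freely on $X_4$, and it is the fundamental group of a closed orientable nilmanifold of dimension $16$. The Cartan--Leray spectral sequence and Poincar\'e duality give
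\[H_{19}(U\backslash X_4,M^*)\cong H_{16}(U,M\otimes M^*)\cong(M\otimes M^*)^U\neq0.\]
This is impossible, since $U\backslash X_4$ has real dimension $14$.
\end{proof}

\section{The Third Homology Group}

In this section the coefficients are $\ZZ$. Theorem \ref{fg} controls the classes in $H_3(X_g)$ that come from $X_g^\circ$. It remains to control the contribution of the boundary.

\begin{proposition}\label{relthree}
For $g\geq5$, the group $Q=H_3(X_g,X_g^\circ)$ is finitely generated.
\end{proposition}

\begin{proof}
The complement of $X_g'$ has real codimension $4$. So \eqref{thom} gives a surjection $\bigoplus_ZH_1(Z^\circ)\to Q$. If $Z\cong X_h\times X_{g-h}$, then
\[H_1(Z^\circ)=H_1(T\Delta_h)\oplus H_1(T\Delta_{g-h}).\]
Since $Z$ is simply-connected, this group is generated by meridians of the strata of codimension two that lie in $Z$.

Such a stratum $\zeta$ lies on two boundary components. The tubes over its two meridians are the two solid tori that make up a small $3$-sphere linking $\zeta$. Up to sign, they therefore define the same class $v_\zeta\in Q$. These classes generate $Q$, so $Q$ is a finitely generated $\ZZ[G]$-module.

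A general point of $\zeta$ is a chain of three curves, of genera $g_1,g_2,g_3$ in this order. Let $\QQ^{2g}=V_1\oplus V_2\oplus V_3$ be the associated splitting. The class $v_\zeta$ lies in the image of $H_1(T\Delta_{g_1+g_2})$ and also in the image of $H_1(T\Delta_{g_2+g_3})$. Call $\zeta$ \emph{good} if $g_1+g_2\geq3$ and $g_2+g_3\geq3$.

The classes of good strata generate $Q$. Indeed, if $\zeta$ is not good, we may assume that $g_2=g_3=1$. Then $v_\zeta$ comes from $H_1(T\Delta_{g-1})$ for a component $X_{g-1}\times X_1$. Apply (B2) and (B3), with the node playing the role of the boundary of the disc. They show that $H_1(T\Delta_{g-1})$ is generated by meridians of strata with genera $(1,g-2,1)$ or $(2,g-3,1)$. These strata are good because $g\geq5$.

Let $\zeta$ be good and put $v=v_\zeta$. By Theorem \ref{fg} in degree one, $v$ is $\{z\}$-torsion for every $z$ in $V_1\oplus V_2$ and every $z$ in $V_2\oplus V_3$. Let $x=x_1+x_2+x_3$ be an arbitrary vector, with $x_i\in V_i$. Put $L=\QQ x_1+\QQ x_3$, and choose $y,y'\in V_2$ with $\langle y,y'\rangle\neq0$.

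For every prime of $v$ in $R(L+\QQ y)$, the vectors $y$, $x_1$, $x_3$, $x_1+y$ and $x_3+y$ are null. So $(x_1+x_3)y$ is a relation. Since $v$ is $\{y'\}$-torsion, Lemma \ref{key} shows that $v$ is $\{x_1+x_3\}$-torsion.

It follows that all the vectors $x_i$ and $x_i+x_j$ are null for every prime of $v$ in $R(L+\QQ x_2)$. Hence $x$ is null as well. Thus $Q$ is $\{x\}$-torsion for every $x$, and Lemma \ref{bounded} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
For $g\geq5$, the outer terms of the exact sequence
\[H_3(T\Delta_g)\to H_3(X_g)\to H_3(X_g,X_g^\circ)\]
are finitely generated, by Theorem \ref{fg} and Proposition \ref{relthree}. The lower bound on the rank is given by Proposition \ref{nonzero}.
\end{proof}

\end{document}
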